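\documentclass[reqno, 12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsthm, amsmath, amsfonts, amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ld}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\nms}[1]{\| #1 \|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Bourgain's $\Lambda(4)$ conjecture for the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the $\Lambda(4)$ constant of the first $N$ squares is $O((\log N)^{1/2})$.
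This proves Bourgain's conjecture that the constant is bounded by a power of $\log N$.
For the contribution of values larger than a constant times $\exp(2(\log\log N)^2)$, we obtain the optimal
power $(\log N)^{1/4}$ up to a power of $\log\log N$.
It follows that a set $A$ of squares up to $N^2$ has additive energy $O(|A|^2\log^2 N)$.
The $L^4$ bound holds for the values of every integer polynomial of degree at least two, uniformly in its coefficients.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Given an integer $N \geq 3$ and $a_1, \ldots, a_N \in \C$, define
\begin{align}\label{fdef}
f(x) := \sum_{n = 1}^{N}a_n e(n^2 x), \qquad x \in \T = \R/\Z,
\end{align}
with $e(z) := e^{2\pi i z}$. For $q \geq 2$, write $K_q(N)$ for the smallest number such that
$$\nms{f}_{q} \leq K_q(N)\nms{f}_2$$
for every choice of coefficients. The fourth moment of $f$ is a weighted count of pairs of lattice points on a common circle $x^2 + y^2 = m$.
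Testing with $a_n = 1$ gives the first inequality below, and Cauchy--Schwarz with the divisor bound gives the second:
\begin{align}\label{old}
(\log N)^{1/4} \lsm K_4(N) \leq \exp\Big(O\Big(\frac{\log N}{\log\log N}\Big)\Big).
\end{align}
Bourgain conjectured that $K_4(N)$ is bounded by a fixed power of $\log N$ (see \cite{b89} and the survey \cite{cg}).
Our main theorem proves this.

\begin{thm}\label{main}
Every $f$ of the form \eqref{fdef} satisfies
\begin{align}\label{maineq}
\nms{f}_4^2 \lsm (\log N)\nms{f}_1\nms{f}_2.
\end{align}
In particular, $K_4(N) \lsm (\log N)^{1/2}$.
\end{thm}

The exponent $4$ is critical for the squares. For $q > 4$, Bourgain \cite{b89} showed that $K_q(N)$ has order $N^{1/2 - 2/q}$.
For $q < 4$, Rudin's conjecture \cite{rudin} asserts that $K_q(N) \lsm_q 1$, and this is open for every $q > 2$.
Theorem \ref{main} and H\"older's inequality give
$$K_q(N) \lsm (\log N)^{1 - 2/q} \quad (2 \leq q \leq 4), \qquad \nms{f}_2 \lsm (\log N)^{1/2}\nms{f}_1.$$
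To our knowledge, no polylogarithmic bound for $K_q(N)$ was previously known for any $q > 2$.

The corresponding question for the parabola is now well understood. For the $L^6(\T^2)$ norm of $\sum_{n \leq N}a_n e(nx_1 + n^2x_2)$,
Bourgain \cite{b93} proved the analogue of \eqref{old}, with lower bound $(\log N)^{1/6}$.
Li \cite{li}, whose paper is our starting point, found explicit constants in the decoupling theorem of Bourgain and Demeter \cite{bd}.
Guth, Maldague, and Wang \cite{gmw} then reduced the loss to a power of $\log N$, and Deng, Fan, Guo, Guo, and Luo \cite{dfggl}
reached the sharp bound $(\log N)^{1/6}$; see also Li and Yung \cite{ly}.
These arguments use the curvature of the frequency set and its affine rescalings. Both are lost once the linear frequency is deleted,
which is the situation in Theorem \ref{main}.

We do not close the gap between the exponents $1/4$ and $1/2$. Our second theorem shows that any excess over $1/4$ has to come
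from the points where $|f|$ is very small compared with its largest possible size $N^{1/2}\nms{f}_2$.

\begin{thm}\label{large}
Let $f$ be as in \eqref{fdef} with $\nms{f}_2 = 1$, and let $t \geq 2$ be an integer. Then, with absolute implied constants,
\begin{align}\label{largeeq}
\int_{\{|f| > 12(\log N)^t\}}|f|^4 \lsm t\log N\int_{\T}|f|^{2 + \frac{2}{2t - 1}} \lsm t(\log N)^{1 + \frac{2}{2t - 1}}.
\end{align}
\end{thm}

\begin{cor}\label{sharp}
\leavevmode
\begin{enumerate}[$(a)$]
\item If $N \geq 16$ and $\nms{f}_2 = 1$, then
$$\int_{\{|f| > 12\exp(2(\log\log N)^2)\}}|f|^4 \lsm \log N\log\log N.$$
\item We have $K_4(N) \lsm (\log N)^{1/4}K_{7/2}(N)^{7/8}$. Thus Rudin's conjecture at the single exponent $7/2$ implies that $K_4(N)$ has order exactly $(\log N)^{1/4}$.
\end{enumerate}
\end{cor}
Part $(a)$ is optimal apart from the factor $\log\log N$; see Remark \ref{example}.

Theorem \ref{main} has the following consequence for lattice points on circles. For $A \subset \{1, \ldots, N\}$, let $r_A(m)$ be the number of points of $A \times A$ on $x^2 + y^2 = m$.
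Chang \cite{chang} conjectured that $\sum_m r_A(m)^2 \lsm_{\vep} |A|^{2 + \vep}$, and Ruzsa conjectured that $r_A(m) \neq 0$ for
$\gtrsim_{\vep}|A|^{2 - \vep}$ values of $m$, in both cases independently of $N$ (see \cite{cg}).
The bounds independent of $N$ in \cite{chang, sanders} save less than a power of $|A|$ over the trivial estimate $\sum_m r_A(m)^2 \leq |A|^3$.

\begin{cor}\label{energy}
For every $A \subset \{1, \ldots, N\}$,
$$\sum_m r_A(m)^2 \lsm |A|^2(\log N)^2 \qquad\text{and}\qquad |\{a^2 + b^2 : a, b \in A\}| \gtrsim \frac{|A|^2}{(\log N)^2}.$$
\end{cor}
So the conjectured exponents hold whenever $\log|A|/\log\log N \rightarrow \infty$. The divisor bound gives them only when $\log |A|$ is much larger than $\log N/\log\log N$.
Bourgain and Li \cite[Appendix]{li} used an effective estimate in the same way to treat sixth-order correlations on circles with many lattice points,
a problem since settled in \cite{cdw, xz}.

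The method also applies to higher degree.
\begin{thm}\label{poly}
Let $P \in \Z[y]$ have degree $k \geq 2$. Then
$$\Big\|\sum_{n = 1}^{N}a_n e(P(n)x)\Big\|_4 \lsm_k (\log N)^{1/2}\Big(\sum_{n = 1}^{N}|a_n|^2\Big)^{1/2}.$$
The implied constant does not depend on the coefficients of $P$.
\end{thm}

\subsection*{Organization of the paper}
Section \ref{avg} proves an almost orthogonality property of the averages of a function over the subgroups $\frac{1}{p}\Z/\Z$ of $\T$.
Theorem \ref{main} and Corollary \ref{energy} are proved in Section \ref{fourth}, Theorem \ref{large} and Corollary \ref{sharp} in Section \ref{largesec},
and Theorem \ref{poly} in Section \ref{polysec}. In the appendix the same method gives a short proof of the known sharp $L^6$ estimate for the parabola.

There is no induction on scales. The ingredients, and their sources, are as follows.
\begin{itemize}
\item Quadratic characters detect squares, as in Heath-Brown's square sieve \cite{hb}. We use them as Fourier multipliers.
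A value of $|f|$ larger than a constant times $\sqrt{Q}\nms{f}_1$ then forces the average of $|f|$ over the coset of $\frac{1}{p}\Z/\Z$ through that point to be
at least twice its mean, for every odd prime $p \leq 2Q$.
\item A nonzero integer $\xi$ satisfies $\sum_{p \mid \xi}\log p \leq \log|\xi|$, which is the basis of Gallagher's larger sieve \cite{gallagher}.
We apply this to the frequencies of the modulus $|f|$. Different sizes of $|f|$ are tested with different primes, so one application covers all sizes.
\item Separating a nonnegative function into its mean and an oscillating part, and estimating the latter in $L^2$, is in the spirit of the high-low method \cite{gmw, ly}.
\item Theorem \ref{large} also uses the moment estimate for character sums of Davenport and Erd\H{o}s \cite{de} and Burgess \cite{burgess}.
\end{itemize}

\subsection*{Notation}
Constants implied by $\lsm$ and $\gtrsim$ are absolute, except for the dependence shown in subscripts.
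The letter $p$ always denotes a prime. The torus carries its Haar probability measure, $\nms{\cdot}_q$ is the $L^q$ norm, and
$\wh{u}(\xi) = \int_{\T}u(x)e(-\xi x)\,dx$. We write $|S|$ for the measure of a subset of a torus and for the cardinality of a finite set.
We use Chebyshev's estimate in the form
\begin{align}\label{cheb}
\sum_{Q < p \leq 2Q}\log p \geq \kappa_0 Q \qquad (Q \geq 2),
\end{align}
where $\kappa_0 > 0$ is absolute.

\section{Properties of the averaging operators}\label{avg}
For a continuous function $u$ on $\T$ and a prime $p$, let
$$E_p u(x) := \frac{1}{p}\sum_{b \bmod p}u\Big(x + \frac{b}{p}\Big), \qquad D_p u := E_p u - \int_{\T}u.$$
Both functions are $1/p$-periodic. The Fourier coefficient of $D_p u$ at $\xi$ is $\wh{u}(\xi)$ if $\xi$ is a nonzero multiple of $p$, and is zero otherwise.

\begin{lemma}\label{orth}
Let $X \geq 3$, and let $u$ be a Lipschitz function on $\T$ with $\nms{u'}_2 \leq X\nms{u}_2$.
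\begin{enumerate}[$(a)$]
\item We have
$$\sum_p (\log p)\nms{D_p u}_2^2 \leq 2(\log X)\nms{u}_2^2.$$
\item If $\mc{P}_0, \mc{P}_1, \ldots$ are pairwise disjoint finite sets of primes, then
$$\sum_{j \geq 0}\Big\|\sum_{p \in \mc{P}_j}(\log p)D_p u\Big\|_2^2 \leq 4(\log X)^2\nms{u}_2^2.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For $\xi \neq 0$ we have $0 \leq \log|\xi| \leq \log X + |\xi|/X$. The triangle inequality in $\ell^2$ and Plancherel therefore give
\begin{align}\label{logweight}
\Big(\sum_{\xi \neq 0}(\log|\xi|)^2|\wh{u}(\xi)|^2\Big)^{1/2} \leq (\log X)\nms{u}_2 + \frac{\nms{u'}_2}{2\pi X} \leq 2(\log X)\nms{u}_2.
\end{align}
By Plancherel, the left side of $(a)$ equals
$$\sum_{\xi \neq 0}|\wh{u}(\xi)|^2\sum_{p \mid \xi}\log p \leq \sum_{\xi \neq 0}(\log|\xi|)|\wh{u}(\xi)|^2.$$
Now $(a)$ follows from Cauchy--Schwarz and \eqref{logweight}.

For $(b)$, let $w_j(\xi)$ be the sum of $\log p$ over the primes $p \in \mc{P}_j$ dividing $\xi$. The left side of $(b)$ equals
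$\sum_{\xi \neq 0}|\wh{u}(\xi)|^2\sum_j w_j(\xi)^2$. Since the sets $\mc{P}_j$ are disjoint,
$$\sum_j w_j(\xi)^2 \leq \Big(\sum_{p \mid \xi}\log p\Big)^2 \leq (\log|\xi|)^2,$$
and we conclude by \eqref{logweight}.
\end{proof}

We will apply Lemma \ref{orth} to powers of $|f|$. The next lemma verifies its hypothesis.
\begin{lemma}\label{lip}
\leavevmode
\begin{enumerate}[$(a)$]
\item If $f$ is a trigonometric polynomial with frequencies in $[-M, M]$, then $u = |f|$ is Lipschitz and $\nms{u'}_2 \leq 2\pi M\nms{u}_2$.
\item If $f$ is as in \eqref{fdef}, $\nms{f}_2 = 1$, and $1 \leq r \leq 2$, then $v = |f|^r$ is Lipschitz and $\nms{v'}_2 \leq 4\pi N^{5/2}\nms{v}_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $(a)$ follows from Plancherel, since $|u'| \leq |f'|$ almost everywhere.
In $(b)$ we have $\nms{f}_{\infty} \leq N^{1/2}$, so $|v'| \leq 2N^{1/2}|f'|$ almost everywhere and $\nms{v'}_2 \leq 4\pi N^{5/2}$.
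Also $\nms{v}_2 = \nms{f}_{2r}^r \geq 1$.
\end{proof}

\section{The fourth moment}\label{fourth}
\subsection{A pointwise inequality}
For an odd prime $p$, let $\chi_p$ be the Legendre symbol and let $\tau_p := \sum_{b \bmod p}\chi_p(b)e(b/p)$. Recall that $|\tau_p| = \sqrt{p}$ and
\begin{align}\label{gauss}
\sum_{b \bmod p}\chi_p(b)e(b\xi/p) = \tau_p\chi_p(\xi) \qquad (\xi \in \Z).
\end{align}

\begin{lemma}\label{pointwise}
Let $f$ be as in \eqref{fdef} and let $p$ be an odd prime. For every $x \in \T$,
\begin{align}\label{reproduce}
f(x) = \frac{1}{\tau_p}\sum_{b \bmod p}\chi_p(b)f\Big(x + \frac{b}{p}\Big) + E_p f(x).
\end{align}
Consequently $|f| \leq 2\sqrt{p}\,E_p|f|$ everywhere.
\end{lemma}
\begin{proof}
By \eqref{gauss}, the first term on the right of \eqref{reproduce} is $\sum_n \chi_p(n^2)a_n e(n^2x)$. This is the part of $f$ with $p \nmid n$.
The second term is the part with $p \mid n$. Taking absolute values in \eqref{reproduce} gives $|f| \leq (\sqrt{p} + 1)E_p|f|$.
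\end{proof}

\subsection{Summing over the primes}
This pointwise inequality is the only arithmetic property of the squares that Theorem \ref{main} needs. We state the rest of the argument
in a form that can be reused in Section \ref{polysec}.

\begin{prop}\label{abstract}
Let $X \geq 3$, $B, Q_0 \geq 1$, and $\kappa > 0$. Let $\mc{P}$ be a set of primes such that
\begin{align}\label{dense}
\sum_{p \in \mc{P},\ Q < p \leq 2Q}\log p \geq \kappa Q \qquad \text{for all } Q \geq Q_0.
\end{align}
Suppose $u \geq 0$ is Lipschitz on $\T$, $\nms{u'}_2 \leq X\nms{u}_2$, and
\begin{align}\label{sub}
u \leq B\sqrt{p}\,E_p u \qquad \text{for all } p \in \mc{P}.
\end{align}
Then
$$\nms{u}_4^4 \leq \big(8B^2Q_0 + 2^{10}B^4\kappa^{-2}(\log X)^2\big)\nms{u}_1^2\nms{u}_2^2.$$
\end{prop}
\begin{proof}
Put $m := \nms{u}_1$. We may assume that $m > 0$. For $j \geq 0$ let
$$Q_j := 2^jQ_0, \qquad \mc{P}_j := \mc{P} \cap (Q_j, 2Q_j], \qquad \ld_j := 2Bm(2Q_j)^{1/2},$$
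and let $U_j := \{\ld_j < u \leq \ld_{j + 1}\}$. The small values satisfy
\begin{align}\label{low}
\int_{\{u \leq \ld_0\}}u^4 \leq \ld_0^2\nms{u}_2^2 = 8B^2Q_0m^2\nms{u}_2^2.
\end{align}
Let $x \in U_j$ and $p \in \mc{P}_j$. By \eqref{sub},
$$E_p u(x) \geq \frac{\ld_j}{B(2Q_j)^{1/2}} = 2m,$$
so $D_p u(x) \geq m$. Summing over $p$ and using \eqref{dense}, we obtain
$$\sum_{p \in \mc{P}_j}(\log p)D_p u(x) \geq \kappa Q_j m \qquad (x \in U_j).$$
Square this, integrate over $U_j$, and sum over $j$. Lemma \ref{orth}$(b)$ gives
$$\kappa^2m^2\sum_{j \geq 0}Q_j^2|U_j| \leq 4(\log X)^2\nms{u}_2^2.$$
On $U_j$ we have $u^4 \leq \ld_{j + 1}^4 = 2^8B^4m^4Q_j^2$. Hence
$$\int_{\{u > \ld_0\}}u^4 \leq 2^8B^4m^4\sum_{j \geq 0}Q_j^2|U_j| \leq 2^{10}B^4\kappa^{-2}(\log X)^2m^2\nms{u}_2^2.$$
Adding \eqref{low} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{abstract} to $u = |f|$, with $\mc{P}$ the set of odd primes. By \eqref{cheb} we may take $Q_0 = 2$ and $\kappa = \kappa_0$.
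By Lemma \ref{pointwise} we may take $B = 2$, and by Lemma \ref{lip}$(a)$ we may take $X = 2\pi N^2$.
This gives \eqref{maineq}. The bound for $K_4(N)$ follows because $\nms{f}_1 \leq \nms{f}_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{energy}]
Take $a_n = 1_A(n)$. Then $\nms{f}_2^2 = |A|$ and $\nms{f}_4^4 = \sum_m r_A(m)^2$, which gives the first estimate.
The second follows from the first by Cauchy--Schwarz, since $\sum_m r_A(m) = |A|^2$.
\end{proof}

\section{Large values}\label{largesec}
In Section \ref{fourth} we used only one large value of $f$ in each coset of $\frac{1}{p}\Z/\Z$.
We now show that $s$ large values in a coset raise the average over that coset by a further factor of about $\sqrt{s}$. This saves one of the two logarithms.

Throughout this section $f$ is as in \eqref{fdef} with $\nms{f}_2 = 1$, $t \geq 2$ is an integer, and
$$r := \frac{2t}{2t - 1}, \qquad v := |f|^r.$$
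Thus $r$ is the exponent dual to $2t$, and $\int_{\T}v \leq 1$.

\subsection{Several large values in one coset}
We need Weil's bound \cite[Theorem 5.41]{ln}: if a monic polynomial $R \in \F_p[y]$ is not a square and has $d$ distinct roots in $\overline{\F}_p$, then
$|\sum_{y \bmod p}\chi_p(R(y))| \leq (d - 1)\sqrt{p}$. The following is a weighted form of the estimate in \cite{de, burgess}.

\begin{lemma}\label{moment}
Let $p$ be an odd prime and let $1 \leq s \leq p^{1/(2t)}$. Let $b_1, \ldots, b_s$ be distinct residues modulo $p$, let $|c_i| \leq 1$, and put
$S(y) := \sum_{i = 1}^{s}c_i\chi_p(y - b_i)$. Then
$$\frac{1}{p}\sum_{y \bmod p}|S(y)|^{2t} \leq (4ts)^t.$$
\end{lemma}
\begin{proof}
After expanding, the left side is at most
$$\sum_{1 \leq i_1, \ldots, i_{2t} \leq s}\frac{1}{p}\Big|\sum_{y \bmod p}\chi_p\big((y - b_{i_1})\cdots(y - b_{i_{2t}})\big)\Big|.$$
There are at most $(2t - 1)!!\,s^t \leq (2ts)^t$ tuples in which every index occurs an even number of times. Each contributes at most $1$.
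Every other tuple contributes at most $2tp^{-1/2}$ by Weil's bound. Since $s^t \leq p^{1/2}$, the total is at most
$(2ts)^t + 2ts^t \leq (4ts)^t$.
\end{proof}

\begin{lemma}\label{many}
Let $p$ be an odd prime, let $1 \leq s \leq p^{1/(2t)}$, and let $x \in \T$. Suppose that $|f(x + b/p)| \geq 6\sqrt{p}$ for at least $s$ residues $b$ modulo $p$. Then
$$D_p v(x) \geq (s/t)^{1/2}.$$
\end{lemma}
\begin{proof}
Choose $s$ such residues $b_1, \ldots, b_s$, and choose $c_i$ of modulus one with $c_if(x + b_i/p) = |f(x + b_i/p)|$. Define $S$ as in Lemma \ref{moment}.
Apply \eqref{reproduce} at each point $x + b_i/p$, multiply by $c_i$, and add. This gives
$$6s\sqrt{p} \leq \frac{1}{\sqrt{p}}\sum_{y \bmod p}|S(y)|\Big|f\Big(x + \frac{y}{p}\Big)\Big| + sE_p|f|(x).$$
Write $Y := (E_p v(x))^{1/r}$, so that $E_p|f|(x) \leq Y$. By H\"older's inequality and Lemma \ref{moment}, the right side is at most
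$$(2\sqrt{pts} + s)Y \leq 3\sqrt{pts}\,Y.$$
Thus $Y \geq 2(s/t)^{1/2}$.

Lemma \ref{pointwise} at the point $x + b_1/p$ also gives $Y \geq E_p|f|(x) \geq 3$. In particular $E_pv(x) = Y^r \geq Y$, and so
$$D_p v(x) \geq Y - 1 \geq Y/2 \geq (s/t)^{1/2}. \qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{large}}
Let $L := \log N > 1$ and $s_0 := \lfloor L\rfloor \geq L/2$. For $j \geq 0$ let
$$Q_j := 2^{j + 1}L^{2t}, \qquad \ld_j := 6(2Q_j)^{1/2}, \qquad U_j := \{\ld_j < |f| \leq \ld_{j + 1}\},$$
and let $\mc{P}_j$ be the set of primes in $(Q_j, 2Q_j]$. We have $\ld_0 = 12L^t$, and $|f|^4 \lsm Q_j^2$ on $U_j$.
Since $2r = 2 + \frac{2}{2t - 1}$, the first inequality in \eqref{largeeq} will follow from
\begin{align}\label{goal}
\sum_{j \geq 0}Q_j^2|U_j| \lsm tL\nms{v}_2^2.
\end{align}
By Lemma \ref{lip}$(b)$, we may apply Lemma \ref{orth} to $v$ with $\log X \lsm L$.

For $p \in \mc{P}_j$ let
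$$n_p(x) := |\{b \bmod p : x + b/p \in U_j\}|.$$
Such a prime is odd and satisfies $s_0 \leq p^{1/(2t)}$ and $\ld_j \geq 6\sqrt{p}$. Lemma \ref{many} therefore gives
\begin{align}\label{dichotomy}
D_p v(x) \geq \Big(\frac{\min(n_p(x), s_0)}{t}\Big)^{1/2} > 0 \qquad (x \in U_j,\ p \in \mc{P}_j).
\end{align}
Let $U_j'$ be the set of $x \in U_j$ such that
$$\sum_{p \in \mc{P}_j,\ n_p(x) \leq s_0}\log p \geq \frac{\kappa_0Q_j}{2},$$
and let $U_j'' := U_j \setminus U_j'$. We estimate the two sets separately.

\medskip
\noindent\textbf{Case 1: the sets $U_j'$.} If $x \in U_j$ and $n_p(x) \leq s_0$, then \eqref{dichotomy} says that $t|D_pv(x)|^2/n_p(x) \geq 1$. Hence
$$\frac{\kappa_0Q_j}{2}|U_j'| \leq t\sum_{p \in \mc{P}_j}(\log p)\int_{U_j}\frac{|D_pv|^2}{n_p}.$$
Any nonnegative $1/p$-periodic function $\phi$ satisfies $\int_{U_j}\phi = p^{-1}\int_{\T}n_p\phi$.
We use this with $\phi = |D_pv|^2/n_p$, set equal to zero where $n_p = 0$. The last integral is then at most $Q_j^{-1}\nms{D_pv}_2^2$.
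By Lemma \ref{orth}$(a)$,
$$\sum_{j \geq 0}Q_j^2|U_j'| \lsm t\sum_p(\log p)\nms{D_pv}_2^2 \lsm tL\nms{v}_2^2.$$

\medskip
\noindent\textbf{Case 2: the sets $U_j''$.} Let $x \in U_j''$. By \eqref{cheb}, the sum of $\log p$ over the primes $p \in \mc{P}_j$ with $n_p(x) > s_0$ is at least $\kappa_0Q_j/2$.
By \eqref{dichotomy}, $D_pv(x) \geq (s_0/t)^{1/2}$ for these primes and $D_pv(x) > 0$ for the other primes in $\mc{P}_j$. Therefore
$$\sum_{p \in \mc{P}_j}(\log p)D_pv(x) \geq \frac{\kappa_0Q_j}{2}\Big(\frac{s_0}{t}\Big)^{1/2}.$$
By Lemma \ref{orth}$(b)$,
$$\sum_{j \geq 0}Q_j^2|U_j''| \lsm \frac{t}{s_0}L^2\nms{v}_2^2 \lsm tL\nms{v}_2^2.$$

The two cases together prove \eqref{goal}. Finally, $2r = 2(2 - r) + 4(r - 1)$, so H\"older's inequality and Theorem \ref{main} give
$$\int_{\T}|f|^{2r} \leq \Big(\int_{\T}|f|^2\Big)^{2 - r}\Big(\int_{\T}|f|^4\Big)^{r - 1} \lsm L^{2(r - 1)} = L^{\frac{2}{2t - 1}}.$$
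This is the second inequality in \eqref{largeeq}. \qed

\begin{proof}[Proof of Corollary \ref{sharp}]
Again let $L = \log N$. For $(a)$, take $t = \lceil\log L\rceil$. Since $N \geq 16$, we have $2 \leq t \leq 2\log L$ and $L^{2/(2t - 1)} \leq \exp(2)$.
The claim now follows from \eqref{largeeq}.

For $(b)$, normalize $\nms{f}_2 = 1$ and take $t = 2$. Splitting the integral according to whether $|f| \leq 12L^2$, we get
$$\int_{\T}|f|^4 \lsm (12L^2)^{1/2}\int_{\T}|f|^{7/2} + L\int_{\T}|f|^{8/3} \lsm L\,K_{7/2}(N)^{7/2}.$$
The last step uses $\nms{f}_{8/3} \leq \nms{f}_{7/2} \leq K_{7/2}(N)$ and $K_{7/2}(N) \geq 1$. The matching lower bound for $K_4(N)$ is in \eqref{old}.
\end{proof}

\begin{rem}\label{example}
Let $a_n = N^{-1/2}$ with $N$ large. Suppose $d \leq N^{1/3}$ is odd, $\gcd(b, d) = 1$, and $|x - b/d| \leq (10N)^{-2}$.
The complete Gauss sum modulo $d$ has modulus $\sqrt{d}$, so partial summation gives $|f(x)| \gtrsim (N/d)^{1/2} \geq N^{1/3}$.
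These arcs are disjoint. Their contribution to $\int|f|^4$ is
$$\gtrsim \sum_{d \leq N^{1/3},\ d \text{ odd}}\frac{\varphi(d)}{d^2} \gtrsim \log N.$$
Thus the factor $\log N$ in Corollary \ref{sharp}$(a)$ is necessary.
\end{rem}

\begin{rem}
The exponent $1/2$ in Theorem \ref{main} arises where $|f|/\nms{f}_2$ is about $\log N$. The relevant primes there have size $(\log N)^2$,
and Lemma \ref{orth} does not rule out that a typical coset through such a point contains about $\sqrt{p}$ large values.
To gain in this range by the argument above, one would need cancellation in bilinear sums of $\chi_p(b - b')$ over arbitrary sets of about $\sqrt{p}$ residues.
This is the familiar square root barrier for Paley graphs, and we do not overcome it.
\end{rem}

\section{General polynomials}\label{polysec}
Fix $k \geq 2$. We first replace the Legendre symbol by a function adapted to the value set of $P$ modulo $p$. We then remove the dependence on the size of the coefficients.

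\subsection{Value sets}
We use the following case of Bombieri's theorem \cite[Theorem 6]{bombieri}. Let $\Gamma \subset \mathbb{A}^j$ be a curve over $\F_p$ of degree $d_1$, not necessarily irreducible.
Let $R$ be a polynomial of degree $d_2$ over $\F_p$ which is nonconstant on every absolutely irreducible component of $\Gamma$. If $d_1d_2 < p$, then
\begin{align}\label{bom}
\Big|\sum_{y \in \Gamma(\F_p)}e(R(y)/p)\Big| \lsm_{j, d_1, d_2}\sqrt{p}.
\end{align}

\begin{lemma}\label{polypoint}
There is a constant $B_k \geq 1$ with the following property. Let $P \in \Z[y]$ have degree $k$ and leading coefficient $c_k$.
Let $p > k^k$ be a prime with $p \equiv 1 \pmod{k}$ and $p \nmid c_k$. Then every trigonometric polynomial $f$ with frequencies in $P(\Z)$ satisfies
$$|f| \leq B_k\sqrt{p}\,E_p|f|.$$
\end{lemma}
\begin{proof}
For $\xi \in \F_p$, let $\nu(\xi) \in \{0, 1, \ldots, k\}$ be the number of solutions of $P(y) = \xi$ in $\F_p$. Let $V := \{\nu \geq 1\}$ and $\delta := |V|/p$.

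We first show that $\delta \leq 1 - \frac{1}{2k}$. The argument is the one behind Hermite's criterion; for stronger results of Wan and Turnwald see \cite{turnwald}.
Put $J := (p - 1)/k$. In $\F_p$, the sum $\sum_y y^i$ equals $0$ for $0 \leq i < p - 1$ and equals $-1$ for $i = p - 1$. Hence
$$\sum_{\xi \in \F_p}(\nu(\xi) - 1)\xi^i = \sum_{y \in \F_p}P(y)^i - \sum_{\xi \in \F_p}\xi^i =
\begin{cases}
0 & \text{if } 0 \leq i < J,\\
-c_k^J & \text{if } i = J.
\end{cases}$$
So $\nu - 1$ does not vanish identically modulo $p$. By the Vandermonde determinant, it is nonzero at no fewer than $J + 1 \geq p/k$ points.
Since $\sum_{\xi}(\nu(\xi) - 1) = 0$ in $\Z$, there are at least as many points with $\nu = 0$ as with $\nu \geq 2$. Thus $\nu$ vanishes at $p/(2k)$ or more points, as claimed.

Next we show that
\begin{align}\label{salem}
\Big|\sum_{\xi \in V}e(b\xi/p)\Big| \lsm_k \sqrt{p} \qquad (b \not\equiv 0 \bmod p).
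\end{align}
We have $1_V = 1 - \prod_{i = 1}^{k}(1 - \nu/i)$. This is a linear combination of $\nu, \nu^2, \ldots, \nu^k$ with coefficients depending only on $k$. For $1 \leq j \leq k$,
$$\sum_{\xi \in \F_p}\nu(\xi)^je(b\xi/p) = \sum_{y \in \Gamma_j(\F_p)}e(bP(y_1)/p),$$
where $\Gamma_j \subset \mathbb{A}^j$ is defined by $P(y_1) = \cdots = P(y_j)$.
Every component of $\Gamma_j$ has dimension at least one, and the function $P(y_1)$ has finite fibers on $\Gamma_j$.
So $\Gamma_j$ is a curve, and $bP(y_1)$ is nonconstant on each of its components. By B\'ezout's theorem the degree of $\Gamma_j$ is at most $k^{j - 1}$.
As $p > k^k$, we may apply \eqref{bom}, and \eqref{salem} follows.

Now expand
$$\frac{1_V(\xi) - \delta}{1 - \delta} = \sum_{b \bmod p}\gamma(b)e(b\xi/p).$$
Then $\gamma(0) = 0$, and the two estimates above give $|\gamma(b)| \lsm_k p^{-1/2}$ for all $b$. The left side equals $1$ at every frequency of $f$. Therefore
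$f(x) = \sum_b\gamma(b)f(x + b/p)$, and the lemma follows from the triangle inequality.
\end{proof}

\subsection{Reducing the coefficients}
\begin{lemma}\label{height}
Let $P \in \Z[y]$ have degree $k$, and put $H := k!(2N^k)^k$. There is a polynomial $\wt{P} \in \Z[y]$ of degree $k$, with $\wt{P}(0) = 0$ and coefficients of modulus at most $H$,
such that every solution in $\{1, \ldots, N\}^4$ of
\begin{align}\label{quad}
P(n_1) + P(n_2) = P(n_3) + P(n_4)
\end{align}
also solves the same equation for $\wt{P}$.
\end{lemma}
\begin{proof}
To each solution of \eqref{quad} associate the linear equation
$$\sum_{i = 1}^{k}z_i(n_1^i + n_2^i - n_3^i - n_4^i) = 0$$
in $z \in \Q^k$. Its coefficients are integers of modulus at most $2N^k$. By Cramer's rule, the space $W$ of common solutions has a basis of integer vectors with entries of modulus at most $H$.
The coefficients of $y, \ldots, y^k$ in $P$ form a vector in $W$ with nonzero last entry. So some basis vector $z$ has $z_k \neq 0$, and we take $\wt{P}(y) = \sum_i z_iy^i$.
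\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
Expanding the fourth power and using Lemma \ref{height} gives
$$\Big\|\sum_{n \leq N}a_ne(P(n)x)\Big\|_4 \leq \nms{f}_4, \qquad\text{where } f(x) := \sum_{n \leq N}|a_n|e(\wt{P}(n)x).$$
Since $\wt{P}$ takes each value at most $k$ times, $\nms{f}_2^2 \leq k\sum_n|a_n|^2$.

Let $\mc{P}$ be the set of primes $p > k^k$ with $p \equiv 1 \pmod{k}$ which do not divide the leading coefficient of $\wt{P}$.
By the prime number theorem in arithmetic progressions, for $Q$ large in terms of $k$,
$$\sum_{p \in \mc{P},\ Q < p \leq 2Q}\log p \geq \frac{Q}{2k} - \log H.$$
Hence \eqref{dense} holds with $\kappa = \frac{1}{4k}$ and some $Q_0 \lsm_k \log N$.
For $u = |f|$, Lemma \ref{polypoint} gives \eqref{sub} with $B = B_k$, and Lemma \ref{lip}$(a)$ allows $X = 2\pi kHN^k$.
Proposition \ref{abstract} now yields $\nms{f}_4^4 \lsm_k (\log N)^2\nms{f}_2^4$.
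\end{proof}

\appendix
\section{The case of the parabola}
Testing each size of the function with primes of a matching size also gives a short proof of the sharp $L^6$ estimate mentioned in the introduction.
The result is not new. It is contained in \cite{dfggl}, which proves a stronger statement; see also \cite{ly}.

\begin{prop}
If $F(x_1, x_2) = \sum_{n = 1}^{N}a_ne(nx_1 + n^2x_2)$ and $\sum_n|a_n|^2 = 1$, then $\int_{\T^2}|F|^6 \lsm \log N$.
\end{prop}
\begin{proof}
Fix an odd prime $p$. Let $F_c$ be the part of $F$ with $n \equiv c \pmod{p}$, and let $g_p := \sum_{c \bmod p}|F_c|^2$.
Then $|F|^2 \leq pg_p$, and $g_p$ is invariant under translation by $\frac{1}{p}\Z^2$.
The residues $c + c'$ and $c^2 + c'^2$ determine the unordered pair $\{c, c'\}$. So the average of $|F|^4$ over any coset of $\frac{1}{p}\Z^2/\Z^2$ is at most $2g_p^2$. It follows that
$$|\{|F|^2 > 2p\}| \leq \frac{1}{4p^2}\int_{\{g_p > 2\}}|F|^4 \leq \frac{1}{2p^2}\int_{\{g_p > 2\}}g_p^2 \leq \frac{2}{p^2}\nms{g_p - 1}_2^2.$$
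The vectors $(n - n', n^2 - n'^2)$ with $n \neq n'$ are distinct, and therefore
$$\nms{g_p - 1}_2^2 = \sum_{n \neq n',\ p \mid n - n'}|a_n|^2|a_{n'}|^2.$$
Multiply the measure estimate by $p^2\log p$ and sum over the odd primes. This gives
$$\int_{\T^2}\ \sum_{3 \leq p < |F|^2/2}p^2\log p \leq 2\sum_{n \neq n'}|a_n|^2|a_{n'}|^2\log|n - n'| \leq 2\log N.$$
By \eqref{cheb}, the integrand is $\gtrsim |F|^6$ wherever $|F|^2 \geq 16$. The remaining points contribute $O(1)$ to $\int_{\T^2}|F|^6$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bombieri}
E.~Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. \textbf{88} (1966), 71--105.

\bibitem{b89}
J.~Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. \textbf{67} (1989), 291--311.

\bibitem{b93}
J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

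\bibitem{bd}
J.~Bourgain and C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. (2) \textbf{182} (2015), 351--389.

\bibitem{burgess}
D.~A. Burgess, \emph{The distribution of quadratic residues and non-residues}, Mathematika \textbf{4} (1957), 106--112.

\bibitem{chang}
M.-C. Chang, \emph{On problems of Erd\H{o}s and Rudin}, J. Funct. Anal. \textbf{207} (2004), 444--460.

\bibitem{cg}
J.~Cilleruelo and A.~Granville, \emph{Lattice points on circles, squares in arithmetic progressions and sumsets of squares}, Additive combinatorics, CRM Proc. Lecture Notes, vol.~43, Amer. Math. Soc., 2007, pp.~241--262.

\bibitem{cdw}
A.~Cushman, C.~Demeter, and S.~Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

\bibitem{de}
H.~Davenport and P.~Erd\H{o}s, \emph{The distribution of quadratic and higher residues}, Publ. Math. Debrecen \textbf{2} (1952), 252--265.

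\bibitem{dfggl}
Y.~Deng, C.~Fan, S.~Guo, Z.~Guo, and Y.~Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{gallagher}
P.~X. Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18} (1971), 77--81.

\bibitem{gmw}
L.~Guth, D.~Maldague, and H.~Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.

\bibitem{hb}
D.~R. Heath-Brown, \emph{The square sieve and consecutive square-free numbers}, Math. Ann. \textbf{266} (1984), 251--259.

\bibitem{li}
Z.~K. Li, \emph{Effective $l^2$ decoupling for the parabola}, with an appendix by J.~Bourgain and Z.~K. Li, Mathematika \textbf{66} (2020), 681--712.

\bibitem{ly}
Z.~K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.

\bibitem{ln}
R.~Lidl and H.~Niederreiter, \emph{Finite fields}, 2nd ed., Cambridge University Press, 1997.

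\bibitem{rudin}
W.~Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. \textbf{9} (1960), 203--227.

\bibitem{sanders}
T.~Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{turnwald}
G.~Turnwald, \emph{A new criterion for permutation polynomials}, Finite Fields Appl. \textbf{1} (1995), 64--82.

\bibitem{xz}
G.~Xie and C.~Zhang, \emph{Sharp bounds for toral eigenfunctions and threefold additive energy on circles}, arXiv:2610.37423.

\end{thebibliography}

\end{document}
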